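\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cT}{\mathfrak T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\mathfrak p}
\newcommand{\vp}{\varphi}
\newcommand{\af}{\mathbb A_f}
\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Factors that determine number fields]{Type III factors that determine algebraic number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
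Let $R$ be the ring of integers of a number field $K$. The Toeplitz algebra of the semigroup of affine maps $x\mapsto ax+b$ of $R^2$ has a natural time evolution with exactly one KMS-state at each inverse temperature $\beta\in(2,3]$. This state generates a factor $M_{K,\beta}$ of type $\mathrm{III}_1$.

We prove that $M_{K,\beta}$, as an abstract von Neumann algebra, determines both the field $K$ and the number $\beta$. Every isomorphism between two such factors induces, functorially, an isomorphism of the fields. In one variable, which is the case studied by Cuntz, Deninger and Laca, the corresponding factors are all isomorphic.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field and $R$ its ring of integers. The maps $x\mapsto ax+b$ of $R$ with $a\neq0$ form a semigroup, and Cuntz, Deninger and Laca \cite{CDL} analyzed the C*-algebra $\cT[R]$ generated by its left regular representation. The norm defines a time evolution on this algebra. At low temperature the KMS-states are sorted by the ideal classes of $K$, while each inverse temperature in the critical interval $(1,2]$ carries a single KMS-state.

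A basic question about this construction, and about the Bost--Connes system \cite{BC} that preceded it, is how much of $K$ can be read off from the operator algebra. Li \cite{Li2} recovered the Dedekind $\zeta$-function from $\cT[R]$, given the number of roots of unity, and the class group from $\cT[R]$ together with its canonical commutative subalgebra. Bruce and Li \cite{BL} showed that this pair determines $K$. The field is also determined by the topological dynamical system underlying its Bost--Connes algebra \cite{CLMS}, and even by that C*-algebra alone, by a theorem of Kubota and Takeishi \cite{KT}. For the crossed product of the finite adeles by $K^*$, Bruce and Takeishi \cite{BT} construct an isomorphism of fields from each isomorphism of C*-algebras.

These theorems rest on topological information, such as primitive ideals, $K$-theory or \'etale groupoids, which is lost in the weak closure. Indeed, in the critical interval the KMS-states of the Bost--Connes systems and of $\cT[R]$ generate injective factors of type $\mathrm{III}_1$, see \cite{BC}, \cite{N1}, \cite{LN}, \cite{N2}. By the theorem of Connes and Haagerup \cite{Ha} there is only one such factor. It knows nothing about the field or the temperature.

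We show that the situation is reversed as soon as one allows two variables. Let $\cT_2[R]$ be the Toeplitz algebra of the semigroup of maps $x\mapsto ax+b$ of $R^2$, where now $a$ is a non-singular matrix over $R$. Its critical interval is $(2,3]$. For each $\beta$ in this interval there is again a single KMS-state, and it generates a factor $M_{K,\beta}$ of type $\mathrm{III}_1$ (Theorem \ref{kms}). Our main result, Theorems \ref{temp} and \ref{field}, is that
$$M_{K_1,\beta_1}\cong M_{K_2,\beta_2}\quad\Longleftrightarrow\quad K_1\cong K_2\ \text{ and }\ \beta_1=\beta_2 .$$
This holds for all number fields. The isomorphism on the left is not required to respect a state, a time evolution, a dense C*-algebra or a commutative subalgebra. Moreover each isomorphism of factors determines an isomorphism of fields, compatibly with composition, so that $\mathrm{Aut}(K)$ is a retract of $\mathrm{Out}(M_{K,\beta})$. Countable groups can be encoded in factors by wreath product constructions designed for the purpose \cite{IPV}. To our knowledge, the present result is the first in which a number field is recovered from the factor generated by an equilibrium state of its own arithmetic system.

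Sections \ref{alg} and \ref{KMS} introduce the algebra and its KMS-states. The methods there are those of \cite{CDL}, \cite{LLN} and \cite{N2}. In section \ref{cartan} we diagonalize the translations. This exhibits $M_{K,\beta}$ as the factor of an equivalence relation on the product of a space of lattices with the torus $T$ dual to $R^2$. The change of picture is related to the duality theorem of Cuntz and Li \cite{CL} and to the examples with two Cartan subalgebras in \cite{OP}.

In section \ref{unique} we prove that the subalgebra generated by the translations is essentially unique. We use Popa's method \cite{Po} of opposing relative property (T) to the Haagerup property, and combine it with an approximation by finite sets of primes. It follows that the torus coordinate is intrinsic up to countably many choices. In section \ref{T} the number $\beta$ then appears as the ratio between two logarithmic Jacobians.

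The field is recovered in section \ref{F}. The difficulty is that an isomorphism of factors yields only a measurable cocycle with values in $\PGL_2(K_2)$, and the group $\GL_2(K_1)$ has no property (T) that would straighten it. We use the divergence of $\sum N(\p)^{2-\beta}$, which is also responsible for the phase transition, to find a Hecke correspondence of $T$ that the isomorphism respects exactly. This correspondence makes the translations by $\p$-power torsion points rigid. The cocycle then becomes a homomorphism, and Margulis' superrigidity theorem applies.

The proof needs both a rigid subgroup and the Haagerup property. In one variable the first is missing and the theorem is false. In three or more variables the second is missing, and we leave the question open. A list of notations is given in the appendix.

\section{The Toeplitz algebra for the $ax+b$-semigroup over $R^2$}\label{alg}

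Let $\Lambda=R^2$, written as columns, and let $S$ be the semigroup of matrices $a\in M_2(R)$ with $\det a\ne0$. The semigroup $P=\Lambda\rtimes S$ lies in the affine group $G=K^2\rtimes\GL_2(K)$, and $G=P^{-1}P$. If $g\in G$ has linear part $a$ we put $N(g)=N(a)=|N_{K/\Qz}(\det a)|$. For $a\in S$ this is the index of $a\Lambda$ in $\Lambda$.

\begin{definition}
The Toeplitz algebra $\cT_2[R]$ is the C*-algebra generated by the left regular representation of $P$ on $\ell^2(P)$. We denote its generators by $u^v$, $v\in\Lambda$, and $s_a$, $a\in S$. The time evolution is given by
$$\sigma_t(u^v)=u^v,\qquad \sigma_t(s_a)=N(a)^{it}s_a .$$
\end{definition}

The $u^v$ are unitaries, the $s_a$ are isometries, and $s_au^v=u^{av}s_a$.

For a non-zero prime ideal $\p$ we always write $q=|R/\p|$, and we denote the completions by $K_\p$ and $\Lambda_\p$. Let $\af$ be the ring of finite adeles of $K$, let $\hat R$ be the closure of $R$ in $\af$, and put $\hat\Lambda=\hat R^2$. Haar measure on $\af^2$ and on $K_\p^2$ is denoted by $\vol$ and normalized on $\hat\Lambda$ and $\Lambda_\p$.

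Let $\Omega$ be the set of all cosets $\omega=b+\ell$, where $b\in\af^2$ and $\ell$ is a compact $\hat R$-submodule of $\af^2$. Each $\omega$ is the product of its components $\omega_\p\subset K_\p^2$. For an open coset $c\in\Omega$ put $\Omega_c=\{\omega:\omega\subset c\}$. Every $\omega$ is the intersection of the open cosets containing it, and by compactness every filter of open cosets arises from some $\omega$ in this way. Hence $\Omega$ is the spectrum of the C*-algebra generated by the characteristic functions of the $\Omega_c$. We give it this topology and write $\Omega_0=\Omega_{\hat\Lambda}$. The following is the analogue of \cite[section 5]{CDL}.

\begin{proposition}
There is a canonical isomorphism
$$\cT_2[R]\cong 1_{\Omega_0}\big(C_0(\Omega)\rtimes_rG\big)1_{\Omega_0}.$$
\end{proposition}

\begin{proof}
Since $G=P^{-1}P$, the algebra $\cT_2[R]$ is the corner given by $1_P$ in the reduced crossed product of the subalgebra of $\ell^\infty(G)$ generated by the translates of $1_P$, see \cite[Corollary 3.10 and section 8.3]{Li1}. We identify this subalgebra with $C_0(\Omega)$.

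Each $\omega$ has the form $b+\rho\hat\Lambda$ with $\rho\in M_2(\af)$, and the condition $\omega\subset c$ is locally constant in $(b,\rho)$. As $G$ is dense in $\af^2\times M_2(\af)$, the map $g\mapsto g\hat\Lambda$ has dense range in $\Omega$. It therefore embeds $C_0(\Omega)$ equivariantly into $\ell^\infty(G)$, and $1_{\Omega_0}$ becomes $1_P$. Every $R$-lattice in $K^2$ is isomorphic to $R\oplus I$ for an ideal $I$, and $I$ is an intersection of two principal fractional ideals \cite[Lemma 4.15]{CDL}. Thus each $\Omega_c$ is an intersection of two translates of $\Omega_0$.
\end{proof}

\section{KMS-states for $2<\beta\le3$}\label{KMS}

From now on $2<\beta\le3$. We call a measure $\mu$ on $\Omega$ \emph{conformal} if $\mu(\Omega_0)=1$ and $\mu(gX)=N(g)^{-\beta}\mu(X)$ for all $g\in G$ and all Borel sets $X$.

The module $\Lambda_\p$ has $1+q+\dots+q^k$ submodules of index $q^k$. Summing over the open cosets in $\Lambda_\p$ we therefore get
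\begin{equation}\label{zeta}
\zeta_\p:=\sum_{c\subset\Lambda_\p}\vol(c)^\beta=(1-q^{1-\beta})^{-1}(1-q^{2-\beta})^{-1}<\infty .
\end{equation}
Give each open coset $c\subset K_\p^2$ the mass $\vol(c)^\beta/\zeta_\p$. The restricted product of these measures is a conformal measure $\mu_\beta$ on $\Omega$. It is invariant under $\af^2\rtimes\SL_2(\af)$.

On the probability space $(\Omega_0,\mu_\beta)$ the components $\omega_\p$ are independent. Define $n_\p$ by $\vol(\omega_\p)=q^{-n_\p}$. Then
\begin{equation}\label{law}
\mathrm{Prob}(n_\p=k)=\zeta_\p^{-1}(1+q^{-1}+\dots+q^{-k})\,q^{k(2-\beta)} .
\end{equation}
In particular, for all sufficiently large $q$,
\begin{equation}\label{large}
\mathrm{Prob}(n_\p=0)>\frac56,\qquad \mathrm{Prob}(n_\p=1)>\frac1{2q}.
\end{equation}

\begin{lemma}\label{free}
The action of $G$ on $(\Omega,\mu_\beta)$ is essentially free.
\end{lemma}

\begin{proof}
Let $g\ne1$. For almost all $\p$ it induces a non-trivial affine automorphism of the plane $\Lambda/\p\Lambda$. The cosets with $n_\p=1$ correspond to the $q(q+1)$ lines in this plane. They are equally likely, and $g$ preserves at most $2q$ of them. Since $\sum_\p 1/q=\infty$, the Borel--Cantelli lemma and \eqref{large} give $g\omega\neq\omega$ almost everywhere on $\Omega_0$. This suffices, because the translates of $\Omega_0$ cover $\Omega$.
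\end{proof}

\begin{lemma}\label{ergodic}
The action $g(\omega,s)=(g\omega,s+\log N(g))$ of $G$ on $\Omega\times\Rz$ is ergodic for the product of $\mu_\beta$ with Lebesgue measure.
\end{lemma}

\begin{proof}
By strong approximation, a bounded invariant function is also invariant under $\af^2\rtimes\SL_2(\af)$. Hence it does not change when finitely many $\omega_\p$ are replaced by cosets of the same volume. On $\Omega_0$ the $\omega_\p$ remain independent after conditioning on the sequence $n=(n_\p)$. By the zero--one law, the restriction of our function to $\Omega_0\times\Rz$ is a function of $(n,s)$. Using the matrices $\mathrm{diag}(r,1)$ we see that it is invariant under
\begin{equation}\label{shift}
(n,s)\mapsto\big((n_\p+\mathrm{ord}_\p r)_\p,\ s+\log|N_{K/\Qz}(r)|\big),\qquad r\in R\setminus\{0\}.
\end{equation}

The law \eqref{law} has density $1+O(1/q)$, uniformly in $k$, with respect to the geometric law $(1-q^{2-\beta})q^{k(2-\beta)}$. By Kakutani's theorem the two product measures are equivalent. The product of the geometric laws is the distribution of $n$ for the KMS-state of $\cT[R]$ at inverse temperature $\beta-1\in(1,2]$, see \cite[Remark 6.8]{CDL}. That state generates a factor of type $\mathrm{III}_1$ by \cite[section 3]{N2}. Hence every bounded function invariant under \eqref{shift} is constant.
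\end{proof}

\begin{theorem}\label{kms}
There is exactly one $\beta$-KMS state $\vp$ on $\cT_2[R]$. It is the composition of $\mu_\beta$ with the canonical conditional expectation, and the von Neumann algebra
$$M_{K,\beta}:=\pi_\vp(\cT_2[R])''=1_{\Omega_0}\big(L^\infty(\Omega,\mu_\beta)\rtimes G\big)1_{\Omega_0}$$
is a factor of type $\mathrm{III}_1$.
\end{theorem}

\begin{proof}
Every conformal measure defines a $\beta$-KMS state through the conditional expectation. Conversely, the restriction of a $\beta$-KMS state to $C(\Omega_0)$ extends to a conformal measure $\mu$, and the state is the one defined by $\mu$ if the action is essentially free for $\mu$ \cite[section 1]{N2}. In view of the two lemmas it remains to prove that $\mu=\mu_\beta$.

The $G$-orbits of open cosets are given by their Steinitz classes, so they are finite in number. Hence $\mu(\Omega_c)\le \mathrm{const}\cdot\vol(c)^\beta$. By \eqref{zeta} and the Borel--Cantelli lemma, each $\omega_\p$ is open for $\mu$-almost every $\omega\in\Omega_0$.

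For a finite set $F$ of primes and a family $c=(c_\p)_{\p\in F}$ of open cosets $c_\p\subset\Lambda_\p$, consider the cylinder
$$[c]=\{\omega\in\Omega_0:\omega_\p=c_\p\text{ for }\p\in F\}.$$
We regard $c$ as an open coset in $\hat\Lambda$ with components $\Lambda_\p$ outside $F$. If $gc=c'$ for two such families, then $g$ preserves these $\Lambda_\p$, so that $g[c]=[c']$. Thus $\mu[c]/\mu_\beta[c]$ depends only on the ideal class of $\prod_{\p\in F}\p^{n_\p}$. Once $F$ contains a fixed finite set of generators of the class group, each class occurs with $\mu_\beta$-probability at least $\varepsilon>0$. By independence, $\varepsilon$ can be chosen independently of $F$. It follows that $\mu\le\varepsilon^{-1}\mu_\beta$. The density $d\mu/d\mu_\beta$ is $G$-invariant, hence equal to $1$ by Lemma \ref{ergodic}.
\end{proof}

\section{The commutative subalgebra defined by the translations}\label{cartan}

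Write $M=M_{K,\beta}$ and let $u_g$, $g\in G$, be the canonical unitaries in the crossed product. An element $z\in M$ has a Fourier expansion $\sum u_gz_g$, where $z_g\in L^\infty(\Omega)$ is supported in $\Omega_0\cap g^{-1}\Omega_0$. One has $\sum|z_g|^2\le\|z\|^2$ and
$$\|z\|_\vp^2:=\vp(z^*z)=\sum_g\|z_g\|_2^2 .$$

Let $T$ be the compact torus dual to $\Lambda$. The $u^v$ generate a von Neumann subalgebra $A\cong L^\infty(T)$ of $M$. The semigroup $S$ acts on $T$ on the right by $(xa)(v)=x(av)$.

Let $\cL$ be the space of closed $\hat R$-submodules of $\hat\Lambda$, and let $\nu$ be the image of $\mu_\beta|_{\Omega_0}$ under $b+\ell\mapsto\ell$. For $a\in S$ and $X\subset\cL$ we have $\nu(aX)=N(a)^{1-\beta}\nu(X)$, since $a\hat\Lambda$ has $N(a)$ cosets in $\hat\Lambda$. The algebras $L^\infty(\cL)$ and $A$ commute, and $\vp$ restricts to a product state on them. They generate
$$B\cong L^\infty(Y,\lambda),\qquad Y=\cL\times T,\qquad\lambda=\nu\times\text{Haar measure}.$$
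Both $A$ and $B$ lie in the centralizer of $\vp$, so there are $\vp$-preserving conditional expectations $E_A$ and $E_B$ onto them.

For $a\in S$ define
$$\tau_a(\ell,x)=(a^{-1}\ell,\,xa)\qquad\text{whenever }\ell\subset a\hat\Lambda .$$
This map is $N(a)$-to-one onto $Y$. On sets where it is injective it multiplies $\lambda$ by $N(a)^{\beta-1}N(a)=N(a)^\beta$. Let $\cR$ be the equivalence relation on $Y$ generated by the maps $\tau_a$.

\begin{lemma}\label{B}
One has $A'\cap M=B$. The algebra $B$ is a Cartan subalgebra of $M$, and the associated equivalence relation is $\cR$. In particular $\cR$ is ergodic.
\end{lemma}

\begin{proof}
If $z$ commutes with $A$, then $\|z_g\|_2$ is invariant under conjugation of $g$ by $\Lambda$. The orbit of $g$ is infinite unless $g$ is a translation. So $z_g=0$ unless $g\in\Lambda$. The remaining coefficients are invariant under $\Lambda$, hence under its closure $\hat\Lambda$, and so lie in $L^\infty(\cL)$. Thus $A'\cap M=B$, and $B$ is maximal commutative.

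For $b\in B$ we have
$$s_ab=(b\circ\tau_a)s_a,\qquad (s_a^*bs_a)(y)=N(a)^{-1}\sum_{\tau_a(y')=y}b(y'),$$
where $b\circ\tau_a$ is extended by zero. Both formulas are immediate when $b$ is the product of some $u^v$ with a function on $\cL$, because $s_a^*u^vs_a$ equals $u^{a^{-1}v}$ for $v\in a\Lambda$ and $0$ otherwise.

Let $X$ be a Borel subset of the domain of $\tau_a$ on which $\tau_a$ is injective, and put $w=N(a)^{1/2}1_Xs_a$. Then $w^*w=1_{\tau_aX}$ and $ww^*\le1_X$. The KMS condition gives $\vp(ww^*)=N(a)^{-\beta}\lambda(\tau_aX)=\lambda(X)$, so $ww^*=1_X$. Hence $w$ is a partial isometry which normalizes $B$ and implements $\tau_a|_X$. Together with $B$ these elements generate $M$. The assertions now follow from \cite{FM}.
\end{proof}

Using the trace form, we identify $T$ with the quotient of the space of row vectors $(K\otimes\Rz)^2$ by a lattice in $K^2$. Then $xa$ is the matrix product. For $x,x'\in T$ we write $x\approx x'$ if
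$$x'\equiv xg\mod K^2\qquad\text{for some }g\in\GL_2(K).$$
This is the orbit relation of the affine group on $(K\otimes\Rz)^2$, restricted to a fundamental domain for the lattice. Outside a saturated null set, which we discard, $g$ is unique. We denote it by $\kappa(x,x')$, and its image in $\PGL_2(K)$ by $\bar\kappa(x,x')$. Clearly $\kappa(x,x')\kappa(x',x'')=\kappa(x,x'')$.

If $y=(\ell,x)$ and $y'=(\ell',x')$ are $\cR$-equivalent, then $x\approx x'$, and we put $\kappa(y,y')=\kappa(x,x')$. Since $\kappa(y,\tau_ay)=a$, we obtain the following.

\begin{lemma}\label{jac}
A partial transformation $x\mapsto x'$ of $T$ with $x\approx x'$ has Jacobian $N(\kappa(x,x'))$ for Haar measure. A partial transformation $y\mapsto y'$ of $Y$ with graph in $\cR$ has Jacobian $N(\kappa(y,y'))^\beta$ for $\lambda$.\qed
\end{lemma}

\section{Uniqueness of the subalgebra of translations}\label{unique}

Let $A_1,A_2$ be commutative von Neumann subalgebras of $M$ which are ranges of faithful normal conditional expectations. Following Popa, one writes $A_1\preceq A_2$ if there are projections $e_i\in A_i$, a normal unital homomorphism $\varrho:A_1e_1\to A_2e_2$ and a non-zero partial isometry $w\in e_1Me_2$ such that $aw=w\varrho(a)$ for all $a\in A_1e_1$. We need two facts, which are valid in type III.

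\begin{itemize}
\item[(I1)] If $A_1\not\preceq A_2$, there are unitaries $w_k\in A_1$ such that $E_{A_2}(zw_kz')\to0$ strongly for all $z,z'\in M$ \cite[Theorem 2.3]{HV}.
\item[(I2)] If $A_1\preceq A_2$ and the algebras $B_i=A_i'\cap M$ are Cartan subalgebras, then $B_2\preceq B_1$ \cite[Lemma 4.9]{HI}, and therefore $B_1$ and $B_2$ are unitarily conjugate \cite[Theorem 2.5]{HV}.
\end{itemize}

By \cite{GHW}, every countable subgroup of $\GL_2$ over a field has the Haagerup property. This means that there are normalized positive definite functions on the group which vanish at infinity and converge pointwise to $1$. The same then holds for $\PGL_2(K)$, which is the quotient of a countable subgroup of $\SL_2(\mathbb C)$ by $\{\pm1\}$.

\begin{lemma}\label{deform}
There are normal unital completely positive maps $\Phi_n:M\to M$ with the following properties.
\begin{itemize}
\item[(a)] $\Phi_n(z)\to z$ strongly for every $z\in M$.
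\item[(b)] Let $(w_k)$ be a bounded sequence such that $E_A(w_kz)\to0$ strongly for all $z\in M$. Then, for each $n$, $\Phi_n(w_k)\to0$ strongly as $k\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
For a finite set $F$ of primes let $G_F$ be the group of those $g\in G$ which map $\Lambda_\p$ onto itself for all $\p\notin F$. It acts on the set of all $\omega$ with $\omega_\p\subset\Lambda_\p$ for $\p\notin F$, and it preserves the probability measure on the components outside $F$. Integration over these components is therefore a $G_F$-equivariant normal conditional expectation $E_F$. It extends to the crossed product by $G_F$.

Let $h$ be a normalized positive definite function on $\GL_2(K)$ vanishing at infinity, viewed as a function on $G$. We compose the multiplier defined by the positive definite function $1_{G_F}h$ with $E_F$. This gives a normal unital completely positive map $\Phi$ on $M$ with
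$$\Phi(z)_g=1_{G_F}(g)\,h(g)\,E_F(z_g).$$
Let $F$ exhaust the primes and let $h\to1$. By martingale convergence and dominated convergence, $\|\Phi(z)-z\|_\vp\to0$. Since this norm defines the strong topology on bounded sets, we obtain (a).

For (b), fix $F$ and $h$. Let $[c]$ run through the cylinders over $F$ and let $z_{g,c}$ be the mean value of $z_g$ on $[c]$. Then
$$\|\Phi(z)\|_\vp^2=\sum_c\mu_\beta[c]\sum_{g\in G_F}|h(g)|^2|z_{g,c}|^2,\qquad\sum_g|z_{g,c}|^2\le\|z\|^2 .$$
Up to an error which is uniformly small on bounded sets, we may restrict the first expression to finitely many $c$ and to finitely many linear parts of $g$. So fix $c$ and the linear part.

For $g\in G_F$ the number $z_{g,c}$ vanishes unless $g[c]\subset\Omega_0$. Two such elements with the same linear part differ by a translation which is integral at every prime. So these elements, if there are any, form a single coset $\Lambda g_0$. The element $z_0=1_{[c]}u_{g_0}^*$ lies in $M$, and
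$$E_A(zz_0)=N(g_0)^{-\beta}\mu_\beta[c]\sum_{v\in\Lambda}z_{vg_0,c}\,u^v .$$
Hence $\sum_{g\in\Lambda g_0}|z_{g,c}|^2$ is a fixed multiple of $\|E_A(zz_0)\|_\vp^2$. For $z=w_k$ this tends to $0$.
\end{proof}

For the rest of the paper we consider two factors $M_i=M_{K_i,\beta_i}$, $i=1,2$, and an isomorphism $\theta:M_1\to M_2$. The objects attached to $M_i$ carry the index $i$. We use $\theta$ to identify both factors with a single factor $M$.

\begin{lemma}\label{intertwine}
One has $A_1\preceq A_2$ and $A_2\preceq A_1$.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first relation. As a module over $\SL_2(\Zz)$, the group $\Lambda_1$ is a finite sum of copies of $\Zz^2$. So the normal subgroup $\Lambda_1$ of $H=\Lambda_1\rtimes\SL_2(\Zz)$ has relative property (T) \cite[Theorem 4.2.2]{BHV}. Consequently, in any unitary representation of $H$, a unit vector which is sufficiently invariant under a suitable fixed finite set is within $1/4$ of a $\Lambda_1$-invariant vector. The group $H$ is represented by unitaries in the centralizer of $\vp_1$.

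Let $\Phi_n$ be the maps of Lemma \ref{deform} for $M_2$, and let $\xi$ be the vector representing $\vp_1$ in the standard form of $M$. Consider the $M$-bimodule $M\otimes_{\Phi_n}L^2(M)$ with its unit vector $\xi_n=1\otimes\xi$. A unitary $w$ in the centralizer of $\vp_1$ commutes with $\xi$, so
$$\langle w\xi_nw^*,\xi_n\rangle=\langle\Phi_n(w)\xi,w\xi\rangle .$$
By Lemma \ref{deform} (a) the vectors $\xi_n$ are almost invariant under conjugation by $H$. For some $n$, therefore, $\xi_n$ is within $1/4$ of a vector which commutes with $\Lambda_1$, and hence with $A_1$. It follows that $\|w\xi_nw^*-\xi_n\|\le1/2$, and thus $\|\Phi_n(w)\xi\|\ge7/8$, for every unitary $w\in A_1$. By Lemma \ref{deform} (b) there is no sequence as in (I1).
\end{proof}

By (I2) and Lemma \ref{B} we may compose $\theta$ with an inner automorphism so that $B_1=B_2$. We do this from now on. Then $(Y_1,\cR_1)$ and $(Y_2,\cR_2)$ are identified, up to null sets, with a single equivalence relation $(Y,\cR)$. The space $Y$ carries two equivalent measures $\lambda_1,\lambda_2$ and two torus coordinates $x_i:Y\to T_i$. By a \emph{partial isomorphism} from $T_1$ to $T_2$ we mean a Borel bijection between two Borel subsets which preserves the class of Haar measure.

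\begin{proposition}\label{pieces}
There are a countable partition of $Y$ into Borel sets $X_j$, up to a null set, and partial isomorphisms $f_j$ from $T_1$ to $T_2$ such that $x_2=f_j\circ x_1$ on $X_j$.
\end{proposition}

\begin{proof}
Let $w$ and $\varrho$ witness $A_1\preceq A_2$. The homomorphism $\varrho$ is composition with a Borel map $\psi$ from a subset of $T_2$ to $T_1$. Since $B$ is a Cartan subalgebra, there is a unitary $U$ normalizing $B$ such that $b=E_B(wU^*)\ne0$. For $a\in A_1e_1$ we get
$$ab=E_B(w\varrho(a)U^*)=b\,U\varrho(a)U^* .$$
Thus, for almost all $y$ in the support of $b$, one has $x_1(y)=\psi(x_2(y'))$ for a point $y'$ equivalent to $y$.

Almost every $\cR$-class meets the support of $b$. The torus coordinates of equivalent points are obtained from each other by countably many Borel maps. Hence there are Borel maps $\psi_k:T_2\to T_1$ such that almost every $y\in Y$ satisfies $x_1(y)=\psi_k(x_2(y))$ for some $k$. In the same way, $x_2(y)=\psi'_l(x_1(y))$ for one of countably many maps $\psi_l'$.

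Partition $Y$ according to the least possible $k$ and $l$. The images of the measure on a piece under $x_1$ and $x_2$ are absolutely continuous. The maps $\psi'_l$ and $\psi_k$ carry them to each other and are mutually inverse almost everywhere for them. So $\psi_l'$ restricts to a partial isomorphism between the sets on which the two densities are positive, up to null sets.
\end{proof}

\section{Recovering the temperature}\label{T}

\begin{theorem}\label{temp}
If $M_{K_1,\beta_1}\cong M_{K_2,\beta_2}$, then $\beta_1=\beta_2$.
\end{theorem}

\begin{proof}
Consider the real-valued cocycles $l_i=\log N(\kappa_i)$ on $\cR$. By Lemma \ref{jac}, $\beta_il_i$ is the logarithmic Jacobian for $\lambda_i$. As the two measures are equivalent, $\beta_1l_1$ and $\beta_2l_2$ are cohomologous.

For $y\in X_j$ let $J(y)$ be the Jacobian of $f_j$ at $x_1(y)$. We can cover $\cR$ by countably many graphs $y\mapsto y'$ on each of which $y\in X_j$, $y'\in X_k$ and $x_i(y')=g_i(x_i(y))$, for fixed $j,k$ and fixed injective pieces $g_i$ of affine maps. On such a graph, $x_1(y)$ lies in the set where the partial isomorphisms $f_k\circ g_1$ and $g_2\circ f_j$ agree. Their Jacobians agree almost everywhere on that set. By Lemma \ref{jac} this means that
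$$J(y')\,N(\kappa_1(y,y'))=N(\kappa_2(y,y'))\,J(y).$$
So $l_1$ and $l_2$ are cohomologous as well.

It follows that $(\beta_1-\beta_2)l_1$ is a coboundary. If $\beta_1\ne\beta_2$, then $\beta_1l_1$ is a coboundary and $\cR$ has an equivalent invariant $\sigma$-finite measure. This is impossible, since $M$ is of type III.
\end{proof}

\section{Recovering the number field}\label{F}

In this section $R,\Lambda,\cL,T,\nu$ and the maps $\tau_a$ refer to $K_1$. We write $Y=\cL\times T$ and use the measure $\lambda_1$. For a positive integer $m$, and an element $\pi\in R$ with $\pi\equiv1\bmod m$ which generates a prime ideal $\p$, we put
\begin{align*}
\Gamma&=\{a\in\SL_2(R):a\equiv1\bmod m\},\\
\Sigma&=\{a\in M_2(R):a\equiv1\bmod m,\ \det a\in\{1,\pi,\pi^2,\dots\}\}.
\end{align*}
Every subgroup of finite index in $\Gamma$ acts ergodically on $T$, because its orbits in $\Lambda\setminus\{0\}$ are infinite.

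Elementary matrices show that $\Gamma$ maps onto $\SL_2(R/\p)$. So $\Gamma$ is transitive on the $q+1$ submodules of index $q$ in $\Lambda_\p$. It follows that $\Gamma$ and $a_0=\mathrm{diag}(\pi,1)$ generate the semigroup $\Sigma$. Indeed, if $a\in\Sigma\setminus\Gamma$, then $a\Lambda\subset\gamma a_0\Lambda$ for some $\gamma\in\Gamma$, and $(\gamma a_0)^{-1}a\in\Sigma$ has determinant $\pi^{-1}\det a$.

The first step is to remove the lattice coordinate.

\begin{lemma}\label{hecke}
One can choose $m$, $\pi$ and a measurable map $f:T\to T_2$, pieced together from the maps $f_j$, such that the following hold.
\begin{itemize}
\item[(a)] For all $a\in\Sigma$ one has $f(xa)\approx f(x)$ almost everywhere.
\item[(b)] There is a non-null set $W\subset Y$ on which $x_2\approx f\circ x_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply the martingale convergence theorem to a non-null piece $X_j$. We obtain a finite set $F$ of primes and a cylinder $Z=\{\ell\in\cL:\ell_{\mathfrak q}=c_{\mathfrak q}\text{ for }\mathfrak q\in F\}$ such that, for a non-null set of $x\in T$, the fibre of $X_j$ over $x$ has relative measure greater than $2/3$ in $Z$. Choose $m$ divisible by all $\mathfrak q\in F$ and such that $m\Lambda_{\mathfrak q}\subset c_{\mathfrak q}$. Every matrix congruent to $1$ modulo $m$ then fixes the modules $c_{\mathfrak q}$. In particular $\Gamma$ preserves $Z$ and the measure on it.

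The $\approx$-class of $x_2(y)$ depends only on the $\cR$-class of $y$. Consider the set of $x\in T$ for which the class of $x_2(\ell,x)$ is constant on a subset of $Z$ of relative measure greater than $2/3$. This set is non-null and $\Gamma$-invariant, hence conull. For such $x$ let $f(x)$ be the first of the points $f_j(x)$ which is defined and lies in this majority class. Then $f(x\gamma)\approx f(x)$ for $\gamma\in\Gamma$. The set
$$W=\{(\ell,x)\in Z\times T:x_2(\ell,x)\approx f(x)\}$$
is $\Gamma$-invariant and has relative measure greater than $2/3$. This gives (b).

Let $\cP$ be the set of prime ideals which satisfy \eqref{large} and have a generator congruent to $1$ modulo $m$. By Dirichlet's theorem for ray classes, $\sum_{\p\in\cP}1/q=\infty$ \cite[VII.13.2]{Neu}. Regard $Z\times T$ as a probability space. The events $\{n_\p=1\}$, $\p\in\cP$, are independent, and their probabilities have an infinite sum. Let $C_k$ count how many of the first $k$ of these events occur. Its variance is at most its mean $\mathbb E(C_k)$, so $C_k/\mathbb E(C_k)\to1$ in $L^2$. Therefore $\mathbb E(1_WC_k)/\mathbb E(C_k)>1/2$ for large $k$. So there is $\p\in\cP$ such that $W$ has relative measure greater than $1/2$ in $\{n_\p=1\}$. Let $\pi\equiv1\bmod m$ be a generator of $\p$.

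Put
$$Z'=\{\ell\in Z:\ell_\p=a_0\Lambda_\p\},\qquad Z''=\{\ell\in Z:\ell_\p=\Lambda_\p\}.$$
Since $W$ is $\Gamma$-invariant and $\Gamma$ is transitive on the submodules of index $q$, the relative measure of $W$ in $Z'\times T$ is greater than $1/2$. By \eqref{large}, its relative measure in $Z''\times T$ is greater than $2/3-1/6=1/2$. The map $\tau_{a_0}$ sends the normalized measure on $Z'\times T$ to the normalized measure on $Z''\times T$. It therefore maps a non-null part of $W$ into $W$. Hence
$$f(xa_0)\approx f(x)$$
on a non-null subset of $T$. This subset is invariant under $\Gamma\cap a_0\Gamma a_0^{-1}$, which has finite index in $\Gamma$, so it is conull. As $\Gamma$ and $a_0$ generate $\Sigma$, we obtain (a).
\end{proof}

Put $\cG=\PGL_2(K_2)$. For pairs $x,x'\in T$ with $x\approx x'$ and $f(x)\approx f(x')$ we define the cocycle
$$\alpha(x,x')=\bar\kappa_2(f(x),f(x'))\in\cG .$$
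For a measurable map $t:T\to\cG$ we write $\alpha^t(x,x')=t(x)^{-1}\alpha(x,x')t(x')$.

Let $D\subset T$ be the group of points annihilated by a power of $\pi$. It is dense, so it acts ergodically by translation. The scalar matrix $\pi$ lies in $\Sigma$. Hence $\alpha(x,x+d)$ is defined almost everywhere for each $d\in D$. The next proof adapts the classical argument for relative property (T) of the plane over a local field \cite[section 1.4]{BHV}.

\begin{lemma}\label{finite}
There are a measurable map $t:T\to\cG$ and a finite subgroup $Q\subset\cG$ such that $\alpha^t(x,x+d)\in Q$ almost everywhere for all $d\in D$.
\end{lemma}

\begin{proof}
Let $h$ be a normalized positive definite function on $\cG$ vanishing at infinity, with GNS triple $(\rho,\mathcal H,\xi)$. On $L^2(T,\mathcal H)$ define a unitary representation of $D$ and isometries $V_a$, $a\in\Sigma$, by
\begin{align*}
(U_d\eta)(x)&=\rho(\alpha(x,x+d))\,\eta(x+d),\\
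(V_a\eta)(x)&=\rho(\alpha(x,xa))\,\eta(xa).
\end{align*}
The cocycle identity gives $U_dV_a=V_aU_{da}$. The dual of the discrete group $D$ is $\Lambda_\p$, and the transpose of $d\mapsto da$ is $v\mapsto av$. Let $\chi_h$ be the spectral measure of the constant function $\xi$ for the representation $U$. It is a probability measure on $\Lambda_\p$, and the spectral measure of $V_a\xi$ is $a_*\chi_h$. Hence, in total variation,
$$\|a_*\chi_h-\chi_h\|^2\le4\|V_a\xi-\xi\|^2=8\int_T\big(1-\mathrm{Re}\,h(\alpha(x,xa))\big)\,dx .$$
The right hand side tends to $0$ as $h\to1$ pointwise.

Suppose that $\chi_h(\{0\})=0$ for all $h$. Project these measures to the compact space $\mathbb P^1(K_{1,\p})$ and take a weak limit as $h\to1$. We obtain a $\Sigma$-invariant probability measure. Being invariant under $a_0$, it is carried by the two fixed points $0,\infty$ of $a_0$. But the matrix $\left(\begin{smallmatrix}1+m^2&m\\ m&1\end{smallmatrix}\right)\in\Gamma$ moves both points out of $\{0,\infty\}$, a contradiction.

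So for some $h$ there is a non-zero $U$-invariant vector $\eta$. By ergodicity $\eta(x)\ne0$ almost everywhere. The function $g\mapsto|\langle\eta(x),\rho(g)\xi\rangle|$ on $\cG$ is non-zero and vanishes at infinity. It attains its maximum on a finite non-empty set $I(x)$, and
$$I(x)=\alpha(x,x+d)\,I(x+d).$$
There are only countably many finite subsets of $\cG$. By ergodicity, $I(x)=t(x)I_0$ for a fixed set $I_0$ and a measurable map $t$. We take for $Q$ the stabilizer of $I_0$.
\end{proof}

We shall use the following case of Margulis' superrigidity theorem \cite[Chapter VIII, Theorem (C)]{Ma}. Let $\Delta$ be a subgroup of finite index in $\SL_2(R[1/\pi])$, and let $\delta:\Delta\to\PGL_2(K_2)$ be a homomorphism with Zariski dense image. Then, up to conjugation in $\PGL_2(K_2)$, the map $\delta$ is induced by an embedding of fields $K_1\to K_2$. The rank condition in that theorem is satisfied because $\p$ and each infinite place contribute one to the rank.

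\begin{lemma}\label{embedding}
There are an embedding $\iota:K_1\to K_2$ and a measurable map $t:T\to\cG$ such that $\alpha^t(x,x')=\iota(\bar\kappa_1(x,x'))$ for almost all pairs on which $\alpha$ is defined.
\end{lemma}

\begin{proof}
Choose $t$ and $Q$ as in Lemma \ref{finite}, with $|Q|$ minimal. For $a\in\Sigma$ consider the map $e(x)=\alpha^t(x,xa)Q$ from $T$ to $\cG/Q$. Since $da\in D$ for $d\in D$, the cocycle identity gives
$$e(x)=\alpha^t(x,x+d)\,e(x+d).$$
By ergodicity $e(x)=t'(x)e_0$ for a fixed point $e_0\in\cG/Q$ and a measurable map $t':T\to Q$. Then all $\alpha^{tt'}(x,x+d)$ lie in the stabilizer of $e_0$ in $Q$. By minimality this stabilizer is $Q$. So $e$ is constant, and its value $\delta(a)$ lies in $N_\cG(Q)/Q$. By the cocycle identity, $\delta:\Sigma\to N_\cG(Q)/Q$ is multiplicative.

Let $H\subset N_\cG(Q)$ be the preimage of $\delta(\Gamma)$. We claim that $H$ is not amenable. Choose a non-null set $X\subset T$ on which $t$ has a constant value $t_0$ and $f$ is a partial isomorphism. If $x,x'\in X$ lie in the same $\Gamma$-orbit, then $\bar\kappa_2(f(x),f(x'))\in t_0Ht_0^{-1}$. If $H$ were amenable, $f$ would embed the orbit relation of $\Gamma$, restricted to $X$, into the orbit relation of an amenable group of affine maps. The orbit relation of $\Gamma$ would then be amenable on $X$, and hence on $X\Gamma$. This is impossible for an essentially free action of a non-amenable group which preserves a finite measure, see \cite{CFW} and \cite[section 4.3]{Zi}. The claim follows.

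Proper algebraic subgroups of $\PGL_2$ are virtually solvable, so $H$ is Zariski dense. As it normalizes the finite group $Q$, we get $Q=1$. The scalar matrix $\pi$ is central in $\Sigma$, so $\delta(\pi)$ centralizes $H$ and is trivial. Therefore the formula $\delta(g)=\delta(\pi^kg)$, with $k$ large, defines a homomorphism on
$$\Delta=\{g\in\SL_2(R[1/\pi]):g\equiv1\bmod m\}.$$
By Margulis' theorem we may multiply $t$ on the right by a constant so that, for an embedding $\iota:K_1\to K_2$,
\begin{equation}\label{onGamma}
\alpha^t(x,x\gamma)=\iota(\gamma)\qquad\text{for }\gamma\in\Gamma .
\end{equation}

It remains to extend \eqref{onGamma} to all pairs. For $g\in\GL_2(K_1)$ and a positive integer $k$ with $kg\in M_2(R)$, put
$$\mathcal E_{g,k}=\{(x,x'):x'k=x(kg),\ f(x)\approx f(x')\}.$$
These sets cover the domain of $\alpha$, and $\kappa_1=g$ on $\mathcal E_{g,k}$. Give $\mathcal E_{g,k}$ the measure obtained by counting the points $x'$ and integrating over $x$. This measure is finite. It is preserved by the action
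$$(x,x')\mapsto(x\gamma,\ x'g^{-1}\gamma g)$$
of the subgroup $\Gamma\cap g\Gamma g^{-1}$, which has finite index in $\Gamma$. By \eqref{onGamma}, this action transforms the function $z=\alpha^t(x,x')\iota(g)^{-1}$ into $\iota(\gamma)^{-1}z\,\iota(\gamma)$. A value which $z$ takes on a non-null set therefore has a finite orbit under these conjugations. It commutes with a Zariski dense subgroup of $\PGL_2$, so it is $1$.
\end{proof}

\begin{theorem}\label{field}
Every isomorphism $\theta:M_{K_1,\beta_1}\to M_{K_2,\beta_2}$ determines an isomorphism of fields $\iota_\theta:K_1\to K_2$. It is the only embedding for which the cocycles $\bar\kappa_2$ and $\iota_\theta\circ\bar\kappa_1$ on $\cR$ are cohomologous. It has the following properties.
\begin{itemize}
\item[(a)] $\iota_{\theta'\theta}=\iota_{\theta'}\iota_\theta$ for composable isomorphisms, and $\iota_\theta=\mathrm{id}$ for inner automorphisms.
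\item[(b)] If $\theta$ is induced by an isomorphism $\iota:K_1\to K_2$, then $\iota_\theta=\iota$.
\end{itemize}
\end{theorem}

\begin{proof}
On the restriction of $\cR$ to the set $W$ of Lemma \ref{hecke}, the cocycle $\bar\kappa_2$ is cohomologous to $(y,y')\mapsto\alpha(x_1(y),x_1(y'))$, by means of the function $y\mapsto\bar\kappa_2(x_2(y),f(x_1(y)))$. By Lemma \ref{embedding} it is therefore cohomologous to $\iota\circ\bar\kappa_1$ there. As $W$ meets almost every class, the two cocycles are cohomologous on all of $\cR$.

Suppose that $\iota'$ is a second embedding with this property. Then there is a measurable map $z:Y\to\cG$ with $z(\tau_\gamma y)=\iota(\gamma)^{-1}z(y)\iota'(\gamma)$ for $\gamma\in\SL_2(R)$. The maps $\tau_\gamma$ preserve the probability measure $\lambda_1$, so some value of $z$ has a finite orbit. Thus $\iota$ and $\iota'$ are conjugate in $\cG$ on a subgroup of finite index in $\SL_2(R)$. For a suitable $k>0$ this subgroup contains the matrices
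$$\begin{pmatrix}1&kr\\0&1\end{pmatrix}\begin{pmatrix}1&0\\kj&1\end{pmatrix},\qquad r\in R,\ j\in\Zz .$$
Comparing the squares of the traces gives $(2+k^2j\,\iota(r))^2=(2+k^2j\,\iota'(r))^2$ for all $r$ and $j$. Hence $\iota=\iota'$.

We had composed $\theta$ with an inner automorphism to make $B_1$ and $B_2$ coincide. Two such choices differ by a unitary normalizing $B_2$. This unitary induces a transformation with graph in $\cR$, which does not change the cohomology class of $\bar\kappa_2$. So $\iota_\theta=\iota$ depends only on $\theta$. Properties (a) and (b) follow from uniqueness. Applying (a) to $\theta$ and $\theta^{-1}$ shows that $\iota_\theta$ is bijective.
\end{proof}

\begin{corollary}
Let $K_1,K_2$ be number fields with rings of integers $R_1,R_2$, and let $\beta_1,\beta_2\in(2,3]$.
\begin{itemize}
\item[(a)] The factors $M_{K_1,\beta_1}$ and $M_{K_2,\beta_2}$ are isomorphic if and only if $K_1\cong K_2$ and $\beta_1=\beta_2$.
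\item[(b)] The natural homomorphism $\mathrm{Aut}(K_1)\to\mathrm{Out}(M_{K_1,\beta_1})$ has a left inverse.
\item[(c)] The C*-dynamical systems $(\cT_2[R_1],\sigma)$ and $(\cT_2[R_2],\sigma)$ are isomorphic if and only if $K_1\cong K_2$.
\end{itemize}
\end{corollary}

\begin{proof}
Parts (a) and (b) follow from Theorems \ref{temp} and \ref{field}. By Theorem \ref{kms}, an isomorphism as in (c) identifies the two $3$-KMS states, and hence the factors which they generate.
\end{proof}

\appendix
\section{List of notations}

The objects $\Lambda$, $S$, $G$, $N$, $\cT_2[R]$, $u^v$, $s_a$, $\Omega$ and $\Omega_0$ are defined in section \ref{alg}, and $q$ is always the norm of $\p$. The measure $\mu_\beta$, the exponents $n_\p$, the cylinders $[c]$, the state $\vp$ and the factor $M_{K,\beta}$ appear in section \ref{KMS}. Section \ref{cartan} introduces the algebras $A\subset B$, the spaces $T$, $(\cL,\nu)$ and $(Y,\lambda)$, the maps $\tau_a$, the relations $\cR$ and $\approx$, and the cocycles $\kappa$ and $\bar\kappa$. For $x_1,x_2,X_j,f_j$ see Proposition \ref{pieces} and the paragraph before it. The symbols $\Gamma$, $\Sigma$, $D$, $\cG$ and $\alpha$ are used in section \ref{F} only.

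\end{document}
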